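\documentclass[oneside,10pt]{article}
\usepackage{times,amsmath,amsfonts,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\PP}{\mathbf{Pr}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Fa}{F_{(\alpha)}}
\newcommand{\Fo}{F_{(1)}}

\begin{document}

\title{Compressed Counting in Constant Update Time\\ and Tight Space Bounds for Entropy Estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Li (2010) showed that $k$ counters estimate the $\alpha$th frequency moment of a nonnegative data stream, $\alpha=1-\Delta<1$, with relative error $O(\Delta/\sqrt k)$. Hence $O(1/\nu^2)$ counters give the Shannon entropy within $\pm\nu$. His algorithm changes all $k$ counters at every update, and its analysis assumes a fully independent random matrix.

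We obtain the error $O(|\Delta|/\sqrt k)$ on both sides of $\alpha=1$ from a sketch that changes \textbf{three} counters per update and stores all of its own randomness. Let $N$ bound the dimension and the total mass. For constant failure probability, each of the following is achieved with $O(1)$ worst-case update time and no random oracle.
\begin{itemize}
\item In the strict Turnstile model, $O(\nu^{-2}\log N)$ bits give the Shannon entropy within $\pm\nu$.
\item In the general Turnstile model, $O(\nu^{-2}\log^3N)$ bits do the same.
\item For each fixed $0<\alpha<2$, the optimal $O(\epsilon^{-2}\log N)$ bits give the $\alpha$th moment of a general Turnstile stream within a factor $1\pm\epsilon$. The best previous update time in this space, for general $\epsilon$, was $O(\log^2(1/\epsilon)\log\log(1/\epsilon))$.
\end{itemize}
We prove matching lower bounds for both entropy problems. Our upper and lower bounds also match in the failure probability, and for R\'enyi entropies, uniformly as $\alpha\to1$.
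\end{abstract}

\section{Introduction}

This paper determines, up to constant factors, how much memory and how much time per update are needed to estimate the entropy of a data stream with deletions.

In the \emph{Turnstile} model a vector $A\in\mathbb Z^D$ starts at zero, and each stream element $(i,I)$ performs
\begin{align}\notag
A[i]\leftarrow A[i]+I,
\end{align}
where $I$ may have either sign. The model is \emph{strict} if $A\ge0$ at all times, and \emph{general} if there is no sign restriction. Our algorithms for the strict model need $A\ge 0$ only at the time of the query. The $\alpha$th frequency moment is
\begin{align}\notag
\Fa=\sum_{i=1}^D|A[i]|^\alpha,\qquad\text{and we write }\ \Delta=1-\alpha .
\end{align}

We assume that $A\ne0$ at the time of the query. The parameter $N$ is a sufficiently large known bound on $D$, on $|I|$ and on the final value of $\Fo$. Time is measured on a word RAM with $\Theta(\log N)$-bit words. Space is measured in bits, and our upper bounds include all stored random bits.

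\subsection{Entropy, Moments, and the Cost of Estimation}

The Shannon and R\'enyi entropies of the stream are
\begin{align}\label{eqn_H}
H=H_1=-\sum_{i=1}^D\frac{|A[i]|}{\Fo}\log\frac{|A[i]|}{\Fo},\qquad\quad
H_\alpha=\frac1\Delta\log\frac{\Fa}{\Fo^\alpha}.
\end{align}
If $A\ge0$, one counter holds $\Fo$ exactly. An additive error $\nu$ in $H_\alpha$ then corresponds to a relative error of about $\epsilon=\nu|\Delta|$ in $\Fa$, so the aim is a moment estimator whose error is proportional to $|\Delta|$.

Fix $\alpha_0\in(0,1/2]$. Constants in the space and time bounds may depend on $\alpha_0$, and on nothing else. Let $\alpha_0\le\alpha\le2$, let $\nu$ be below a small constant, and let $\delta\le1/3$ satisfy $\nu^{-2}\log(1/\delta)\le N^{0.9}$. We show that the one-pass space complexity of estimating $H_\alpha$ within $\pm\nu$, with failure probability $\delta$, is
\begin{align}\label{eqn_strict}
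&\Theta\left(\frac{\log(1/\delta)}{\nu^2}\,\log N\right)&&\text{in the strict model,}\\\label{eqn_general}
&\Theta\left(\frac{\log(1/\delta)}{\nu^2}\,\min\left\{\log^2N,\ \frac1{\Delta^2}\right\}\log N\right)&&\text{in the general model.}
\end{align}
Both bounds are attained with worst-case update time $O(\log(1/\delta))$.

\subsection{The Role of Update Time in Applications}

Entropy is a standard statistic for detecting anomalies in network traffic \cite{LCD,Lall}. There every packet is an update, while queries are comparatively rare. With a dense projection, halving $\nu$ quadruples the work per packet. With the sketch below, this work does not depend on $\nu$. The general model arises when two traffic histograms are subtracted, and (\ref{eqn_general}) gives the extra memory that this costs.

\subsection{Previous Algorithms and Lower Bounds}

The bounds quoted here are for constant $\delta$.

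\begin{itemize}
\item \emph{Compressed Counting (CC)} \cite{Li09} projects $A\ge0$ with maximally skewed stable variables. Our starting point is the estimator of Li \cite{Li10}, see also \cite{LZ}, whose relative variance is $\Delta^2(3-2\Delta+O(1/k))/k$ for $\alpha<1$. Clifford and Cosma \cite{CC} treat $\alpha=1$ directly. These sketches give the entropy in $O(\nu^{-2}\log N)$ bits with a random oracle, and the standard use of Nisan's generator costs another factor $\log N$; see \cite{JW19}.

\textbf{Comparison}: Their update time is $\Omega(\nu^{-2})$. We make it $O(1)$, remove the oracle at no cost in space, and include $\alpha>1$.

\item For $\Fa$ in the general model, Kane, Nelson and Woodruff \cite{KNW} proved the space bound $\Theta(\epsilon^{-2}\log N)$. Constant update time in this space was known for $\alpha=2$ \cite{CCF,TZ}. For $\alpha<2$, Kane, Nelson, Porat and Woodruff \cite{KNPW} obtained $O(\log^2(1/\epsilon)\log\log(1/\epsilon))$. Kacham, Pagh, Thorup and Woodruff \cite{KPTW} obtained $O(\log N)$ when $\epsilon\le N^{-c}$.

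\textbf{Comparison}: We obtain $O(1)$ for all $\epsilon$. Unlike \cite{KNPW,KPTW}, we never identify the large coordinates.

\item Harvey, Nelson and Onak \cite{HNO} interpolate between several moments. In the general model, with an oracle, they estimate $H$ in $\nu^{-2}\log^3N\cdot(\log\log N+\log(1/\nu))^{O(1)}$ bits. The known lower bounds are $\Omega(\nu^{-2}\log N/\log(1/\nu))$ in the strict model \cite{KNW} and $\Omega(\nu^{-2}\log N)$ for Turnstile streams, as recorded in \cite{JW19}. Lower bounds with a factor $\log(1/\delta)$ for problems of this kind go back to Jayram and Woodruff \cite{JW11}.

\textbf{Comparison}: Our lower bound in (\ref{eqn_strict}) is a modest refinement of the geometric scaling argument of \cite{KNW}. The one in (\ref{eqn_general}) gains a factor $\log^2N$ and separates the two models. Streams without deletions admit smaller space \cite{JW19}, and we do not study them.
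\end{itemize}

Several of our ingredients have earlier sources. Taking a logarithm to undo hash collisions is the idea of linear counting \cite{WVT}. The logarithm of an empirical characteristic function, at a scale set by a rough estimate, is used for dense stable projections in \cite{KNW}. Integral representations of moments are used in sketching by Cohen \cite{Cohen}, Wang \cite{Wang}, and Pettie and Wang \cite{PW}. Pareto weights appear in \cite{Li07,AKO}, and our two-level hash function is a variant of that in \cite{DM}. The main new step is Lemma \ref{lem_row}.

\section{The Proposed Algorithm}

Let $k$ be a prime. Draw a 4-wise independent function $h=(h_1,h_2)$ from $\{1,\dots,D\}$ to $\mathbb Z_k^2$ with uniform values. Independently, for each $g\in\mathbb Z_k$, draw a uniformly random affine bijection $\pi_g$ of $\mathbb Z_k$, these $k$ bijections being independent. A \emph{row} of a vector $z\in\mathbb R^D$ consists of the $k$ counters
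\begin{align}\label{eqn_row}
\sum_{i:\,b(i)=j}z_i\quad(j\in\mathbb Z_k),\qquad\text{where }\ b(i)=\pi_{h_1(i)}(h_2(i)).
\end{align}
Conditioning on the $\pi_g$ shows that $b$ is also 4-wise independent and uniform.

Let $0<\alpha<2$. Take two sequences $(U_i)$ and $(U_i')$, each pairwise independent and uniform on $(0,1)$, and put
\begin{align}\notag
W_i=U_i^{-1/\alpha},\qquad V_i=\max\left\{1,\ \left(\frac{1-\alpha/2}{U_i'}\right)^{1/\alpha}\right\}.
\end{align}
With $\circ$ denoting the coordinatewise product, the sketch consists of
\begin{align}\notag
\text{a row $X$ of $A$,}\qquad\text{a row $Y$ of $W\circ A$,}\qquad\text{a row $Z$ of $V\circ A$.}
\end{align}
The three hash functions and the two sequences are mutually independent. An update changes one counter in each row.

The third row only sets a scale. With $\bar Z$ the mean of its counters, put
\begin{align}\label{eqn_T}
R=10^4\Big(\sum_j(Z_j-\bar Z)^2\Big)^{\alpha/2},\qquad T=\left(\frac{(2-\alpha)k}{4000R}\right)^{1/\alpha}.
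\end{align}
(If $R=0$, the algorithm outputs zero.) Let $\ii=\sqrt{-1}$, and let $\mathcal L(\zeta)$ be the principal logarithm of $\max\{\RE\zeta,1/8\}+\ii\IM\zeta$. This function is 8-Lipschitz on $\mathbb C$. For any row $X$, define
\begin{align}\label{eqn_Psihat}
\hat\Psi_X(t)=k\left[\ii tX_0+\mathcal L\Big(\frac1k\sum_je^{\ii t(X_j-X_0)}\Big)\right].
\end{align}
The sum $m=\sum_jX_j=\sum_iA[i]$ is known exactly, and it equals $\Fo$ if $A\ge0$. All our estimators are read from the single complex number
\begin{align}\label{eqn_Jhat}
\hat J=\int_0^T\frac{\hat\Psi_X(t)-\ii tm}{t^{1+\alpha}}\,dt+\frac{\hat\Psi_Y(T)}{\alpha T^\alpha}.
\end{align}
The integral converges because its numerator is $O(t^2)$ near zero. The estimators are
\begin{align}\label{eqn_est}
\hat F_{(\alpha),re}=-\frac{\RE\hat J}{c_\alpha},\qquad
\hat F_{(\alpha),im}=\frac{T^\Delta m+\Delta\IM\hat J}{\kappa_\alpha},\qquad
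\hat H=\log(Tm)+\gamma-1+\frac{\IM\hat J}{m},
\end{align}
where $\gamma$ is Euler's constant and
\begin{align}\notag
c_\alpha=\frac{\pi}{2\Gamma(1+\alpha)\sin(\pi\alpha/2)},\qquad \kappa_\alpha=\frac{\Gamma(2-\alpha)\sin(\pi\alpha/2)}{\alpha}.
\end{align}

In this section $C$ denotes an absolute constant, which may change from line to line.

\begin{theorem}\label{thm_main}
Let $k\ge10^4$ be prime, $0<\alpha<2$, and $A\in\mathbb R^D\setminus\{0\}$. With probability at least $0.95$,
\begin{align}\notag
&|\hat F_{(\alpha),re}-\Fa|\le\frac{C}{\sqrt k}\,\Fa,\\\notag
&|\hat F_{(\alpha),im}-\Fa|\le\frac{C|\Delta|}{\sqrt k}\,\Fa&&\text{if $A\ge0$ and $|\Delta|\le1/2$,}\\\notag
&|\hat H-H|\le\frac{C}{\sqrt k}&&\text{if $A\ge0$ and $\alpha=1$.}
\end{align}
\textbf{Proof:} See Appendix \ref{proof_thm_main}.
\end{theorem}

For $A\ge0$, one of the first two estimators therefore has relative error $O(|\Delta|/\sqrt k)$ at every $\alpha\in(0,2)$.

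\subsection{The Characteristic Function of One Row}

For $z\in\mathbb R^D$, write
\begin{align}\notag
\Psi(z)=\sum_i(e^{\ii z_i}-1),\qquad\Lambda(z)=\sum_i\min\{1,z_i^2\}.
\end{align}

\begin{lemma}\label{lem_row}
Let $X$ be a row of a fixed vector $z$ with $\Lambda(z)\le k$. Then
\begin{align}\notag
E\left|\frac1k\sum_je^{\ii X_j}-\exp\left(\frac{\Psi(z)}k\right)\right|\le C\,\frac{\Lambda(z)}{k^{3/2}}.
\end{align}
\textbf{Proof:} See Appendix \ref{proof_lem_row}.
\end{lemma}

To recover the imaginary part of $\Psi$, we must choose the correct branch of the logarithm. This is the purpose of $X_0$ in (\ref{eqn_Psihat}).

\begin{lemma}\label{lem_log}
Let $X$ be a row of a fixed vector $z$, and let $T>0$ be fixed with $\Lambda(Tz)\le k/4$. There is an event $\mathcal E$ of probability at least $1-4\Lambda(Tz)/k$ such that
\begin{align}\notag
E\left(|\hat\Psi_X(t)-\Psi(tz)|\,1_{\mathcal E}\right)\le C\,\frac{\Lambda(tz)}{\sqrt k}\qquad\text{for every }0\le t\le T.
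\end{align}
\textbf{Proof:} See Appendix \ref{proof_lem_log}.
\end{lemma}

\subsection{The Weighted Rows}

\begin{lemma}\label{lem_weighted}
Let $Y$ be a row of a random vector $z$ whose coordinates are pairwise independent, with $z$ independent of the hash function. Let $T>0$ be fixed with $E\Lambda(Tz)\le k/1000$. With probability at least $0.99$,
\begin{align}\notag
|\hat\Psi_Y(T)-E\Psi(Tz)|\le C\sqrt k.
\end{align}
\textbf{Proof:} See Appendix \ref{proof_lem_weighted}.
\end{lemma}

\begin{lemma}\label{lem_scale}
Let $k\ge10^4$. With probability at least $0.99$, we have $\Fa\le R\le10^8\Fa$. This remains true if the $V_i$ are multiplied by factors in $[1/2,2]$ that depend only on $(U_i')$.

\noindent\textbf{Proof:} See Appendix \ref{proof_lem_scale}.
\end{lemma}

\subsection{Why the Estimators Work}

The number $\hat J$ estimates the L\'evy--Khintchine integral of a maximally skewed stable law. The following identities are classical.

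\begin{lemma}\label{lem_J}
For $0<\alpha<2$ and $T>0$, let $J=\int_0^\infty\left(\Psi(tA)-\ii tm1_{t\le T}\right)t^{-1-\alpha}dt$. Then $\RE J=-c_\alpha\Fa$. If $A\ge0$, then
\begin{align}\notag
\IM J=\frac{\kappa_\alpha\Fa-T^\Delta m}{\Delta}\quad(\alpha\ne1),\qquad\quad \IM J=m\left(H+1-\gamma-\log(Tm)\right)\quad(\alpha=1).
\end{align}
\textbf{Proof:} See Appendix \ref{proof_lem_J}.
\end{lemma}

An error in $\IM J$ is thus multiplied by $\Delta$ when we solve for $\Fa$. This is the gain of CC.

The first row estimates the integrand for $t\le T$. Its counters resemble $k$ samples from a compound Poisson law with characteristic function $\exp(\Psi(tA)/k)$. Independent samples would estimate $\Psi(tA)$ with an error of order $\sqrt{\Lambda(tA)}$, which is too large for small $t$. In a row, however, every coordinate occurs exactly once. The first-order fluctuation cancels, and the error drops to $\Lambda(tA)/\sqrt k$.

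Beyond $T$ the first row may be too crowded to invert. The second row covers this range by letting coordinate $i$ sample its own point $t=TW_i$ from the density proportional to $t^{-1-\alpha}$.

\section{The Tail Bounds and the Space Complexity}

Theorem \ref{thm_main} uses real numbers. The next theorem accounts for finite precision, for the evaluation of the weights, and for the failure probability.

\begin{theorem}\label{thm_upper}
Let $\alpha_0\le\alpha\le2$, $\ 0<\nu,\epsilon<1$ and $0<\delta\le1/3$. There are one-pass algorithms which, with probability at least $1-\delta$,
\begin{enumerate}
\item[(a)] estimate $H_\alpha$ within $\pm\nu$ when $A\ge0$, using $O(\nu^{-2}\log(1/\delta)\log N)$ bits;
\item[(b)] estimate $\Fa$ within a factor $1\pm\epsilon$ for arbitrary $A$, using $O(\epsilon^{-2}\log(1/\delta)\log N)$ bits.
\end{enumerate}
They use no random oracle. Their worst-case update time is $O(\log(1/\delta))$, and their setup and query times are polynomial in the space bound.

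\noindent\textbf{Proof:} See Appendix \ref{proof_thm_upper}.
\end{theorem}

No algorithm uses less space than (a), whatever its running time.

\begin{theorem}\label{thm_lower}
There is $\nu_0>0$, depending only on $\alpha_0$, with the following property. Let $\alpha_0\le\alpha\le2$, $\ \nu\le\nu_0$, $\ \delta\le1/3$ and $\nu^{-2}\log(1/\delta)\le N^{0.9}$. A one-pass algorithm that estimates $H_\alpha$ within $\pm\nu$ with probability $1-\delta$ in the strict Turnstile model needs $\Omega(\nu^{-2}\log(1/\delta)\log N)$ bits, even with a random oracle.

\noindent\textbf{Proof:} See Appendix \ref{proof_thm_lower}.
\end{theorem}

In terms of moments, we obtain the complexity of the problem for which CC was designed.

\begin{corollary}\label{cor_moment}
Let $\alpha_0\le\alpha\le2$, $\ \epsilon\le1/2$ and $\Delta^2/\epsilon^2\le N^{0.8}$. In the strict Turnstile model, estimating $\Fa$ within a factor $1\pm\epsilon$ with probability $2/3$ takes
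\begin{align}\notag
\Theta\left(\left(1+\frac{\Delta^2}{\epsilon^2}\right)\log N\right)
\end{align}
bits. This bound is attained with $O(1)$ update time.

\noindent\textbf{Proof:} See Appendix \ref{proof_thm_lower}.
\end{corollary}

\section{Entropy in the General Turnstile Model}

When signs are allowed, $\Fo$ is no longer known and $\IM J$ no longer determines $\Fa$. A relative error $\epsilon$ in the mass of the large coordinates can move the entropy by about $\epsilon\log N$. The next theorem shows that the resulting loss is unavoidable and that there is no other loss.

\begin{theorem}\label{thm_general}
Let $\alpha_0\le\alpha\le2$, $\ 0<\nu<1$, $\ 0<\delta\le1/3$, and $\lambda=\min\{\log N,1/|\Delta|\}$. In the general Turnstile model, $H_\alpha$ can be estimated within $\pm\nu$ with probability $1-\delta$ using
\begin{align}\notag
O\left(\lambda^2\nu^{-2}\log(1/\delta)\log N\right)
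\end{align}
bits, $O(\log(1/\delta))$ worst-case update time, and no random oracle. Under the conditions on $\nu$ and $\delta$ in Theorem \ref{thm_lower}, every one-pass algorithm needs this much space up to a constant factor, even with a random oracle.

\noindent\textbf{Proof:} See Appendix \ref{proof_thm_general}.
\end{theorem}

\section{Conclusion}

The $O(|\Delta|/\sqrt k)$ accuracy of Compressed Counting can be obtained without dense projections or full independence. Three hashed rows suffice. For constant failure probability, rows of this kind give optimal space and constant update time simultaneously, for moments and for entropies, in both Turnstile models.

Our constants are large and have not been optimized. In particular, we do not improve the variance constant $3-2\Delta$ of \cite{Li10}, and we make no empirical claims. The bounds in bits are not uniform as $\alpha\to0$. We also leave open whether the update time $O(\log(1/\delta))$ is optimal as $\delta\to0$.

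\appendix

\section{Proof of Theorem \ref{thm_main}}\label{proof_thm_main}

Integrating one coordinate at a time gives
\begin{align}\notag
S:=\int_0^\infty\frac{\Lambda(tA)}{t^{1+\alpha}}\,dt=\frac{2\Fa}{\alpha(2-\alpha)}.
\end{align}
Condition on a third row for which the conclusion of Lemma \ref{lem_scale} holds. Then $T$ is fixed, and
\begin{align}\label{eqn_load}
\frac{k}{2\cdot10^{11}}\ \le\ \alpha T^\alpha S=\frac{k\Fa}{2000R}\ \le\ \frac k{2000}.
\end{align}
Each $TW_i$ has density $\alpha T^\alpha t^{-1-\alpha}$ on $[T,\infty)$. Consequently
\begin{align}\notag
E\Psi(TW\circ A)=\alpha T^\alpha\int_T^\infty\frac{\Psi(tA)}{t^{1+\alpha}}\,dt,\qquad\quad
\Lambda(TA)\le E\Lambda(TW\circ A)\le\alpha T^\alpha S .
\end{align}
The first identity gives
\begin{align}\notag
\hat J-J=\int_0^T\frac{\hat\Psi_X(t)-\Psi(tA)}{t^{1+\alpha}}\,dt+\frac{\hat\Psi_Y(T)-E\Psi(TW\circ A)}{\alpha T^\alpha}.
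\end{align}
Apply Lemma \ref{lem_log} to $X$. Its event $\mathcal E$ has probability at least $0.998$. By Tonelli's theorem, the modulus of the first term, multiplied by $1_{\mathcal E}$, has expectation at most $CS/\sqrt k$. By Markov's inequality, with a larger $C$, that term is at most $CS/\sqrt k$ with probability at least $0.98$. By Lemma \ref{lem_weighted} and the left side of (\ref{eqn_load}), the second term is at most $CS/\sqrt k$ with probability at least $0.99$. Including the third row, with probability at least $0.95$,
\begin{align}\label{eqn_Jerr}
|\hat J-J|\le CS/\sqrt k.
\end{align}

By Lemma \ref{lem_J}, the estimators (\ref{eqn_est}) are exact when $\hat J=J$. Since $\Gamma(1+\alpha)\le2$ and $\sin(\pi\alpha/2)\le\frac\pi2\alpha(2-\alpha)$, we have $S\le4c_\alpha\Fa$. This gives the first claim. For $|\Delta|\le1/2$ we have $S\le3\Fa$ and $\kappa_\alpha\ge0.4$. This gives the other two. $\Box$

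\section{Proof of Lemma \ref{lem_row}}\label{proof_lem_row}

Write $\Lambda=\Lambda(z)$ and $B=k^2$. Call the elements $e=(g,c)$ of $\mathbb Z_k^2$ \emph{cells}, and write $e\in g$ when the first coordinate of $e$ is $g$. Call an index $i$ \emph{small} if $|z_i|\le1$, and \emph{large} otherwise. Let $\sigma$ be the sum of $z_i$ over the small indices. For small $i$, put $\theta_{ie}=z_i(1_{h(i)=e}-1/B)$, and define
\begin{align}\notag
s_e=\sum_{i\text{ small}}\theta_{ie},\qquad\quad \chi_e=s_e^2-\sum_{i\text{ small}}\theta_{ie}^2=\sum_{i\ne l\text{ small}}\theta_{ie}\theta_{le}.
\end{align}
Let $n_e$ be the number of large indices in cell $e$, and let $u_e$ be $s_e$ plus the sum of their values $z_i$. Then
\begin{align}\label{eqn_cells}
\sum_es_e=0,\qquad\quad X_j=\frac\sigma k+\sum_gu_{(g,\pi_g^{-1}(j))}.
\end{align}
Also $\sum_e\chi_e=\sum_{i\ne l\text{ small}}z_iz_l(1_{h(i)=h(l)}-1/B)$. By 4-wise independence, terms belonging to different unordered pairs $\{i,l\}$ are uncorrelated, both in this sum and in $\chi_e$. Hence
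\begin{align}\label{eqn_moments}
Es_e^2\le\frac\Lambda B,\qquad E\chi_e^2\le\frac{2\Lambda^2}{B^2},\qquad E\Big(\sum_e\chi_e\Big)^2\le\frac{2\Lambda^2}B.
\end{align}
Finally, put
\begin{align}\notag
\Phi=\frac1k\sum_je^{\ii(X_j-\sigma/k)},\qquad\quad\phi_g=\frac1k\sum_{e\in g}\exp(\ii u_e).
\end{align}

\paragraph{Step 1: the bijections.} Fix $h$, and let $v_g=1-|\phi_g|^2$. A random affine bijection sends any two distinct points to a uniform pair of distinct points. The average of $\exp(\ii u_e-\ii u_{e'})$ over distinct $e,e'\in g$ is $1-\frac k{k-1}v_g$. By (\ref{eqn_cells}),
\begin{align}\notag
E(\Phi\mid h)=\prod_g\phi_g,\qquad\quad E(|\Phi|^2\mid h)=\frac1k+\frac{k-1}k\prod_g\Big(1-\frac k{k-1}v_g\Big).
\end{align}
To compare these, take independent variables $\xi_g\in\mathbb Z_k$, where $\xi_g$ is zero with probability $1-v_g$ and is otherwise a uniform nonzero element. Then $|E(\Phi\mid h)|^2$ is the probability that all $\xi_g$ vanish. Every nontrivial Fourier coefficient of the law of $\xi_g$ equals $1-\frac k{k-1}v_g$. By Fourier inversion, $E(|\Phi|^2\mid h)$ is the probability that $\sum_g\xi_g=0$.

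If the sum vanishes but not all terms do, at least two terms are nonzero. Given which terms are nonzero, the sum vanishes with probability at most $1/(k-1)$. Thus
\begin{align}\notag
E\Big(\Big|\Phi-\prod_g\phi_g\Big|^2\ \Big|\ h\Big)\le\frac1{k-1}\sum_{g<g'}v_gv_{g'}\le\frac1k\Big(\sum_gv_g\Big)^2.
\end{align}
Now $v_g\le2(1-\RE\phi_g)\le\frac1k\sum_{e\in g}(s_e^2+4n_e)$, so $E\sum_gv_g\le5\Lambda/k$. Therefore
\begin{align}\label{eqn_step1}
E\Big|\Phi-\prod_g\phi_g\Big|\le\frac{5\Lambda}{k^{3/2}}.
\end{align}

\paragraph{Step 2: from the product to an exponential.} Let $\Lambda_g=\sum_{i:\,h_1(i)=g}\min\{1,z_i^2\}$. We use the inequalities $|\exp(\ii u_e)-1-\ii s_e|\le2(s_e^2+n_e)$ and $\theta_{ie}^2\le z_i^2(1_{h(i)=e}+B^{-2})$. They give
\begin{align}\notag
k|\phi_g-1|\le\Big|\sum_{e\in g}s_e\Big|+2\sum_{e\in g}|\chi_e|+2\Lambda_g+\frac{2k\Lambda}{B^2}.
\end{align}
By pairwise independence, the first term has second moment at most $\Lambda/k$, and $E\Lambda_g^2\le\Lambda/k+\Lambda^2/k^2$. By (\ref{eqn_moments}), $E(\sum_{e\in g}|\chi_e|)^2\le2\Lambda^2/k^2$. Since $\Lambda\le k$, we get $E|\phi_g-1|^2\le C\Lambda/k^3$.

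Both $\phi_g$ and $\exp(\phi_g-1)$ lie in the closed unit disc, and they differ by at most $|\phi_g-1|^2/2$. Write $\Psi(u)=\sum_e(\exp(\ii u_e)-1)=k\sum_g(\phi_g-1)$. Replacing the factors one at a time gives
\begin{align}\label{eqn_step2}
E\Big|\prod_g\phi_g-\exp\Big(\frac{\Psi(u)}k\Big)\Big|\le\frac{C\Lambda}{k^2}.
\end{align}

\paragraph{Step 3: collisions inside cells.} We show that
\begin{align}\label{eqn_step3}
E|\Psi(u)+\ii\sigma-\Psi(z)|\le\frac{C\Lambda}{\sqrt k}.
\end{align}
We first remove the large indices. Checking the cases $n_e=0$, $n_e=1$ and $n_e\ge2$ gives
\begin{align}\notag
\Big|\exp(\ii u_e)-\exp(\ii s_e)-\sum_{i\text{ large},\ h(i)=e}(\exp(\ii z_i)-1)\Big|\le2n_e|s_e|+3n_e(n_e-1).
\end{align}
There are at most $\Lambda$ large indices. For each of them, conditioning on $h(i)$ shows that $Es_{h(i)}^2\le\Lambda/B\le1/k$. The right side, summed over $e$, therefore has expectation at most $2\Lambda/\sqrt k+3\Lambda^2/B\le5\Lambda/\sqrt k$.

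For the small indices, write
\begin{align}\label{eqn_K}
\exp(\ii s)-1-\ii s=s^2K(s),\qquad K(s)=-\int_0^1(1-y)\exp(\ii ys)\,dy.
\end{align}
Then $|K|\le1/2$ and $|K'|\le1/6$. Because $\sum_es_e=0$, the linear terms cancel exactly. What remains to be bounded is the following expression, in which $i$ runs over the small indices:
\begin{align}\notag
\sum_es_e^2K(s_e)-\sum_iz_i^2K(z_i)
={}&K(0)\sum_e\chi_e+\sum_e\chi_e\big(K(s_e)-K(0)\big)\\\notag
&+\sum_{i,e}\big(\theta_{ie}^2-z_i^21_{h(i)=e}\big)K(s_e)+\sum_iz_i^2\big(K(s_{h(i)})-K(z_i)\big).
\end{align}
We bound the expected moduli of the four terms.
\begin{itemize}
\item The first is at most $\Lambda/\sqrt B$, by (\ref{eqn_moments}).
\item The second is at most $B(\Lambda/B)^{3/2}=\Lambda\sqrt{\Lambda/B}$, by (\ref{eqn_moments}) and Cauchy--Schwarz.
\item The third is at most $2\Lambda/B$, because $\sum_e|\theta_{ie}^2-z_i^21_{h(i)=e}|\le3z_i^2/B$.
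\item Conditioning on $h(i)$ gives $E(s_{h(i)}-z_i)^2\le z_i^2/B^2+\sum_{l\ne i\text{ small}}z_l^2/B\le\Lambda/B$. So the fourth is at most $\Lambda\sqrt{\Lambda/B}$.
\end{itemize}
Since $\Lambda/B\le1/k$, this proves (\ref{eqn_step3}).

The numbers $\Psi(u)+\ii\sigma$ and $\Psi(z)$ have nonpositive real parts, and the exponential is 1-Lipschitz on that half-plane. The lemma now follows from (\ref{eqn_step1}), (\ref{eqn_step2}) and (\ref{eqn_step3}). $\Box$

\section{Proof of Lemma \ref{lem_log}}\label{proof_lem_log}

Let $\mu=\frac1k\sum_{i:\,T|z_i|\le1}z_i$, and let $\mathcal E$ be the event $T|X_0-\mu|\le1/2$. Each index with $T|z_i|>1$ lands in counter $0$ with probability $1/k$. A union bound for these indices, and Chebyshev's inequality for the others, give $\PP(\mathcal E^c)\le4\Lambda(Tz)/k$.

For $t\le T$ we have $|\Psi(tz)-\ii tk\mu|\le2\Lambda(Tz)\le k/2$. On $\mathcal E$, the number $w=\Psi(tz)/k-\ii tX_0$ therefore satisfies $|w|\le1$. Then $\RE e^w\ge e^{-1}\cos1>1/8$, and so $\mathcal L(e^w)=w$. Since $\mathcal L$ is 8-Lipschitz, on $\mathcal E$ we have
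\begin{align}\notag
|\hat\Psi_X(t)-\Psi(tz)|\le8k\Big|\frac1k\sum_je^{\ii tX_j}-\exp\Big(\frac{\Psi(tz)}k\Big)\Big|.
\end{align}
Now apply Lemma \ref{lem_row} to $tz$. $\Box$

\section{Proof of Lemma \ref{lem_weighted}}\label{proof_lem_weighted}

Given $z$, call the outcome bad if $\Lambda(Tz)>k/4$, or if $\Lambda(Tz)\le k/4$ and the event of Lemma \ref{lem_log} fails. In both cases its conditional probability is at most $4\Lambda(Tz)/k$. Its total probability is thus at most $0.004$.

The expectation of $|\hat\Psi_Y(T)-\Psi(Tz)|$ over the remaining outcomes is at most $CE\Lambda(Tz)/\sqrt k\le C\sqrt k$. By pairwise independence,
\begin{align}\notag
E|\Psi(Tz)-E\Psi(Tz)|^2\le\sum_iE|e^{\ii Tz_i}-1|^2\le4E\Lambda(Tz)\le k.
\end{align}
Markov's and Chebyshev's inequalities finish the proof. $\Box$

\section{Proof of Lemma \ref{lem_scale}}\label{proof_lem_scale}

For $v\ge1$ we have $\PP(V_i>v)=(1-\alpha/2)v^{-\alpha}$. So for $0<s\le1$,
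\begin{align}\notag
E\min\{1,s^2V_i^2\}=s^2+s^2\int_1^{1/s}(2-\alpha)v^{1-\alpha}dv=s^\alpha.
\end{align}
Let $z=V\circ A$. It follows that $E\Lambda(z/r)=\sum_i\min\{1,|A[i]/r|^\alpha\}$ for $r>0$. Note that $\|z\|_2\ge r$ if and only if $\Lambda(z/r)\ge1$.

If $r^\alpha=1000\Fa$, Markov's inequality gives $\PP(\|z\|_2\ge r)\le0.001$. Now let $r^\alpha=\Fa/1000$. If some $|A[i]|\ge r$, then $\|z\|_2\ge r$ always. Otherwise $\Lambda(z/r)$ has mean $1000$ and variance at most $1000$, so $\PP(\|z\|_2<r)\le0.002$. Thus $\|z\|_2^\alpha$ is within a factor $1000$ of $\Fa$ with probability at least $0.997$. Perturbing the weights costs at most another factor $4$.

For any fixed $z$, we have the identity behind the estimator of \cite{TZ}:
\begin{align}\notag
\sum_j(Z_j-\bar Z)^2=\Big(1-\frac1k\Big)\|z\|_2^2+\sum_{i\ne l}z_iz_l\Big(1_{b(i)=b(l)}-\frac1k\Big).
\end{align}
The last sum has second moment at most $2\|z\|_2^4/k$. As $k\ge10^4$, the left side is within a factor $2$ of $\|z\|_2^2$ with probability at least $0.999$. Altogether, $R/10^4$ is within a factor $8000$ of $\Fa$ with probability at least $0.99$. $\Box$

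\section{Proof of Lemma \ref{lem_J}}\label{proof_lem_J}

The real part follows from the standard integral $\int_0^\infty(1-\cos tx)t^{-1-\alpha}dt=c_\alpha|x|^\alpha$. For $0<\alpha<1$, the Mellin transform of the sine gives $\int_0^\infty t^{-1-\alpha}\sin t\,dt=-\Gamma(-\alpha)\sin(\pi\alpha/2)=\kappa_\alpha/\Delta$. Hence for $x>0$,
\begin{align}\notag
\int_0^\infty\frac{\sin tx-tx1_{t\le T}}{t^{1+\alpha}}\,dt=\frac{\kappa_\alpha x^\alpha-T^\Delta x}\Delta.
\end{align}
The left side is analytic for $0<\RE\alpha<2$, so the identity extends to this strip. Since $\kappa_\alpha=1+(1-\gamma)\Delta+O(\Delta^2)$, the value at $\alpha=1$ is $x(1-\gamma-\log(Tx))$. It remains to sum over $x=A[i]$. $\Box$

\section{Proof of Theorem \ref{thm_upper}}\label{proof_thm_upper}

It is enough to succeed with probability $0.8$ using $O(k\log N)$ bits and $O(1)$ update time, where $k$ is a prime of size $C/\nu^2$ or $C/\epsilon^2$. We then take the median of $O(\log(1/\delta))$ independent copies. We may assume that $N$ is a power of two. We may also assume $k\le N$, since otherwise we can store $A$.

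Replace $\alpha$ by a nearest multiple of $N^{-3}$ in $[\alpha_0,2)\setminus\{1\}$. This changes $\log\Fa$ by $O(N^{-3}\log N)$. It changes $H_\alpha$ by $O(N^{-3}\log^2N)$, because $H_\alpha=\int_0^1\varphi'(s\Delta)ds$, where $\varphi$ is the cumulant generating function of $\log(\Fo/|A[i]|)\in[0,\log N]$ under the distribution $|A[i]|/\Fo$. Both changes are negligible.

We show below how to retain (\ref{eqn_Jerr}) on a word RAM. Part (b) then uses $\hat F_{(\alpha),re}$. For part (a), substitute $\Fo=m$ in (\ref{eqn_H}), together with $\hat F_{(\alpha),im}$ if $|\Delta|\le1/2$ and $\hat F_{(\alpha),re}$ otherwise.

\paragraph{Computing a weight in constant time.} Put $P=k\lceil\log N\rceil$, $\ \eta=P^{-1/\alpha_0}$, and $W^*=\min\{N^2,1/U\}^{1/\alpha}$. We compute a fixed-point number $\tilde W$ with $|\tilde W/W^*-1|\le\eta$.

Write $\max\{U,N^{-2}\}=2^{-a}y$ with $a$ an integer and $1\le y<2$. The leading bit can be located in constant time \cite{FW}. Keep the first $O(\log P)$ bits of $y$. Since $\log_2W^*=(a-\log_2y)/\alpha$, it suffices to evaluate $\log_2$ on $[1,2]$ and $2^x$ on $[0,1]$ with error $P^{-c}$, for a large constant $c$.

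Divide each interval into $\Theta(\sqrt P)$ equal pieces. For each piece, store a Taylor polynomial of sufficiently large constant degree with $O(\log P)$-bit coefficients. The packed tables occupy $O(\sqrt P\log P)=O(k\log N)$ bits, and an evaluation takes constant time. The resulting $\tilde W$ is a step function of $U$ with $P^{O(1)}$ steps.

The same routine, followed by one multiplication and one comparison, gives each $V_i$ within a factor $2$, unless some $U_i'<N^{-2}$. That exception has probability at most $1/N$. So Lemma \ref{lem_scale} applies, and on its event $N^{-O(1)}\le T\le N^{O(1)}$.

\paragraph{The bias of the rounded weights.} We have $E\Lambda(T\tilde W\circ A)\le(1+\eta)^2k/2000\le k/1000$, so Lemma \ref{lem_weighted} applies. Replacing $W$ by $W^*$ changes $E\Psi(TW\circ A)$ by at most $2D/N^2$. If $|x'-x|\le\eta|x|$, then
\begin{align}\notag
&|e^{\ii x'}-e^{\ii x}|\le\min\{2,\eta|x|\}\le2|x|^\alpha/P&&(\alpha\le1),\\\notag
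&|e^{\ii x'}-e^{\ii x}-\ii(x'-x)|\le2\eta|x|\min\{1,|x|\}\le2|x|^\alpha/P&&(\alpha>1).
\end{align}
Let $\mu_0=0$ if $\alpha\le1$, and $\mu_0=E(\tilde W-W^*)$ otherwise. This constant can be computed by summing over the steps of $\tilde W$. Apply the inequalities with $x=TA[i]W^*$ and $x'=TA[i]\tilde W$. Since $E(W^*)^\alpha=1+2\log N$ and $T^\alpha\Fa\le k$, we get
\begin{align}\notag
\left|E\Psi(T\tilde W\circ A)-\ii Tm\mu_0-E\Psi(TW\circ A)\right|=O(1).
\end{align}
We therefore subtract $\ii Tm\mu_0$ from $\hat\Psi_Y(T)$. The remaining bias is absorbed in the error $C\sqrt k$ of Lemma \ref{lem_weighted}.

\paragraph{Hash functions and counters.} The affine bijections take $O(k\log k)$ bits. For each $h$, and for $U$ and $U'$, use an independent random polynomial $f$ of degree at most $3$ modulo a prime $p=\Theta(N^c)$, with $c$ a large constant.

For $h$, reduce $f(i)$ modulo $k^2$. In the analysis, whenever $f(i)$ lies in the last incomplete block of $k^2$ residues, redraw $h(i)$ uniformly. This gives an exactly uniform, 4-wise independent function. It agrees with the implemented one except with probability $Dk^2/p$.

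For $U_i$, use $f(i)/p$. In the analysis, add an independent uniform number from $[0,1/p)$. The resulting variables are exactly uniform and pairwise independent. The addition changes one of the step-function weights with probability at most $DP^{O(1)}/p$. The same applies to $U_i'$. For large $c$, all these exceptions have total probability $O(1/N)$.

After a common scaling, the weights are integers of size $N^{O(1)}$, and so are the final counters. We keep the counters modulo a sufficiently large $2^{O(\log N)}$. An update then takes $O(1)$ word operations.

\paragraph{The integral.} Let $t_0=\min\{T,N^{-2}\}$ and $Q(t)=\Psi(tA)-\ii tm$. For $t\le t_0$, we have $\Lambda(tA)=t^2\|A\|_2^2$. By (\ref{eqn_K}), also $|Q(t)/t^2-Q(t_0)/t_0^2|\le\|A\|_2^2/N$. So $Q(t_0)t_0^{-\alpha}/(2-\alpha)$ is within $S/N$ of the integral over $[0,t_0]$. Using $\hat\Psi_X(t_0)$ in place of $\Psi(t_0A)$ adds an expected error $O(S/\sqrt k)$ on $\mathcal E$, by Lemma \ref{lem_log}.

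On $[t_0,T]$, we integrate the term $\ii tm$ exactly if $\alpha\le1$, and keep it in the integrand otherwise. With respect to $d\log t$, the true integrand is then
\begin{align}\notag
\left(\Psi(tA)-\ii tm1_{\alpha>1}\right)t^{-\alpha}.
\end{align}
Its modulus is at most $2\Fa\le S$, and the range of $\log t$ has length $O(\log N)$. Monte Carlo integration with $k\lceil\log N\rceil^2$ independent uniform values of $\log t$ has standard deviation $O(S/\sqrt k)$. The nodes are independent of the sketch. Using $\hat\Psi_X$ in place of $\Psi$ therefore again adds an expected error $O(S/\sqrt k)$ on $\mathcal E$.

The nodes are generated and discarded one at a time. Since $|\Delta|$ and $2-\alpha$ are at least $N^{-3}$, every step of the query has magnitude and Lipschitz constant $N^{O(1)}$ on the good events. Thus $O(\log N)$-bit arithmetic suffices. By Markov's inequality, (\ref{eqn_Jerr}) holds for the computed value with probability at least $0.8$, with a larger $C$. $\Box$

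\section{Proofs of Theorem \ref{thm_lower} and Corollary \ref{cor_moment}}\label{proof_thm_lower}

We use a direct sum of Hamming distance problems, in the spirit of \cite{KNW,JW11}. Write $\dist$ for Hamming distance.

\begin{lemma}\label{lem_comm}
There are absolute constants $c,\theta_0>0$ with the following property. Let $\theta\le\theta_0$, $\ \delta\le1/3$ and $d=\lfloor c\theta^{-2}\log(1/\delta)\rfloor$. Alice holds $u_1,\dots,u_L\in\{0,1\}^d$. Bob holds an index $j$, the strings $u_{j+1},\dots,u_L$, and $v\in\{0,1\}^d$. Suppose that, with public randomness and one message from Alice, Bob estimates $q=\dist(u_j,v)/d$ within $\pm\theta$ with probability $1-\delta$. Then the message has $\Omega(Ld)$ bits.
\end{lemma}

\noindent\textbf{Proof:} We use the standard lower bound on binomial tails. There are absolute constants $c_1,c_2>0$ such that a sum of $r\ge1$ independent uniform signs exceeds $y$ in modulus with probability at least $c_1e^{-c_2y^2/r}$, for all $0\le y\le r/4$. Take $c=1/(40c_2)$, and take $\theta_0\le1/80$ small enough that $d\ge1$.

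The median of $2s+1$ repetitions fails with probability at most $4^s\delta^{s+1}(1-\delta)^s\le\delta(8/9)^s$. At the cost of a constant factor, we may therefore assume failure probability $\delta'=c_1\delta/40$. Give the players uniform inputs, and fix the public randomness so that the average failure probability is at most $\delta'$. Let $\Pi$ be the message.

Given $(\Pi,j,u_{>j})$, call a string $u$ \emph{consistent} if Bob's answer is within $\theta$ of $\dist(u,v)/d$ for all but a $10\delta'$ fraction of the strings $v$. By Markov's inequality, $u_j$ is consistent with probability at least $0.9$.

Suppose that two consistent strings $u,u'$ have distance $r\ge d/10$. For uniform $v$, the difference $\dist(u,v)-\dist(u',v)$ is a sum of $r$ independent signs. It exceeds $2\theta d$ in modulus with probability at least $c_1e^{-40c_2\theta^2d}\ge c_1\delta>20\delta'$. This contradicts consistency.

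So if Bob picks any consistent string (or any string, when there is none), he recovers $u_j$ with an expected fraction of wrong bits at most $0.2$. The binary entropy of $0.2$ is less than $0.73$ bits. By Fano's inequality and concavity, the conditional entropies of $u_j$ given $(\Pi,u_{>j})$ sum over $j$ to at most $0.73Ld$ bits. By the chain rule, $\Pi$ carries at least $0.27Ld$ bits of information. $\Box$

\paragraph{Proof of Theorem \ref{thm_lower}.} Let $L=\lfloor0.01\log_2N\rfloor$. Encode $u\in\{0,1\}^d$ as $e(u)\in\{0,1\}^{2d}$ by replacing $0$ with $(1,0)$ and $1$ with $(0,1)$. For each $l\le L$, Alice inserts $2^le(u_l)$ in a separate block of coordinates. She then sends the state of the algorithm. Bob deletes the blocks above $j$ and adds $2^je(v)$ to block $j$. The vector is nonnegative at all times.

Entropies are unchanged by scaling, so divide the final vector by $2^j$. Then
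\begin{align}\notag
\frac{\Fa}d=2^\alpha+(2-2^\alpha)q+a_\alpha,\qquad\frac{\Fo}d=2+a_1,\qquad\text{where }\ a_\alpha=\sum_{l=1}^{j-1}2^{-l\alpha}=O(1).
\end{align}
Bob does not know the lower blocks, but he knows their contribution exactly. This is why a ratio of $2$ between scales is enough. Thus $H_\alpha$ is a known function of $q\in[0,1]$, with
\begin{align}\notag
\frac{\partial H_\alpha}{\partial q}=\frac{2-2^\alpha}{1-\alpha}\cdot\frac d{\Fa}\ge\frac1{4+a_\alpha}=\Omega(1).
\end{align}
The case $\alpha=1$ follows by continuity. An estimate of $H_\alpha$ within $\pm\nu$ therefore gives $q$ within $\theta=C\nu$. Choose $\nu_0\le\theta_0/C$, and take $d$ as in Lemma \ref{lem_comm}. Then $d=O(N^{0.9})$, so the dimension $2dL$ and the mass, which is at most $2^{L+2}d$, are both at most $N$. The lemma gives the theorem. $\Box$

\paragraph{Proof of Corollary \ref{cor_moment}.} Since $\Fa=m^\alpha e^{\Delta H_\alpha}$, the upper bound is Theorem \ref{thm_upper}(a) with $\nu=\min\{1/2,\epsilon/(2|\Delta|)\}$.

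Conversely, a $1\pm\epsilon$ estimate of $\Fa$ gives $H_\alpha$ within $2\epsilon/|\Delta|$ in the reduction above, where Bob knows $\Fo$. This proves the lower bound if $2\epsilon/|\Delta|\le\nu_0$.

Otherwise it suffices to prove $\Omega(\log N)$. Take an integer constant $\rho$ with $\rho^{\alpha_0}\ge10$. Alice holds $\Theta(\log N)$ uniform bits $u_l$ and inserts $\rho^{2l+u_l}$ in coordinate $l$. After Bob deletes the coordinates above $j$, the ratio $\Fa/\rho^{\alpha(2j+u_j)}$ lies in $[1,10/9]$. The estimate then reveals $u_j$ with probability $2/3$. Fano's inequality and the chain rule finish the proof as before. $\Box$

\section{Proof of Theorem \ref{thm_general}}\label{proof_thm_general}

\paragraph{The upper bound.} Let $k$ be a prime of size $C\lambda^2/\nu^2$. As in Appendix \ref{proof_thm_upper}, assume $k\le N$, round $\alpha$ so that $|\Delta|\ge N^{-3}$, and aim for success probability $0.8$.

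If $|\Delta|\ge1/\log N$, use Theorem \ref{thm_upper}(b) to estimate $\Fa$ and $\Fo$, each within a factor $1\pm\nu|\Delta|/12$. Substituting in (\ref{eqn_H}) proves the claim.

Now let $|\Delta|<1/\log N$. Build the three rows for order $1$, so that $W_i=1/U_i$. Condition on the event of Lemma \ref{lem_scale}, so that $T=\Theta(k/\Fo)$. These rows give $\Fo$ with relative error $O(1/\sqrt k)$. We will also estimate
\begin{align}\notag
G=\frac{\Fa-\Fo}\Delta\qquad\text{within }\ O\left(\frac{\Fo\log N}{\sqrt k}\right).
\end{align}
This suffices, because
\begin{align}\notag
H_\alpha=\log\Fo+\frac1\Delta\log\Big(1+\Delta\frac G{\Fo}\Big),\qquad\frac{|G|}{\Fo}=O(\log N),\qquad1+\Delta\frac G{\Fo}\ge\frac1e.
\end{align}

Define
\begin{align}\notag
\psi(t)=-\RE\Psi(tA),\qquad r(t)=\frac{t^\Delta/c_\alpha-1/c_1}\Delta,\qquad\ell(w)=\frac{w^\Delta-1}\Delta.
\end{align}
By Lemma \ref{lem_J}, $G=\int_0^\infty\psi(t)r(t)t^{-2}dt$. Also $r(Tw)=r(T)+T^\Delta\ell(w)/c_\alpha$. With a single variable $W=1/U$, it follows that
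\begin{align}\label{eqn_G}
G=\int_0^T\frac{\psi(t)r(t)}{t^2}\,dt+\frac{r(T)}T\,E\psi(TW)+\frac{T^\Delta}{c_\alpha T}\,E\big(\psi(TW)\ell(W)\big).
\end{align}
We have $|r(t)|\le C(1+|\log t|)\max\{t,1/t\}^{|\Delta|}$. In particular, $r(t)=O(\log N)$ for $N^{-O(1)}\le t\le N^{O(1)}$. Likewise $T^\Delta=O(1)$.

For the first term of (\ref{eqn_G}) we use the row $X$. For each nonzero coordinate, substitute $t=s/|A[i]|$, and use $1\le|A[i]|\le N$ and $|\Delta|\le1/4$. This gives
\begin{align}\notag
\int_0^\infty\frac{\Lambda(tA)|r(t)|}{t^2}\,dt
&\le C\Fo\log N\int_0^\infty\min\{1,s^{-2}\}(1+|\log s|)\max\{s,1/s\}^{1/4}ds\\\notag
&=O(\Fo\log N).
\end{align}
Lemma \ref{lem_log} and Markov's inequality give the required accuracy. For the second term we use the row $Y$. By Lemma \ref{lem_weighted}, the error is $O(\sqrt k\log N/T)=O(\Fo\log N/\sqrt k)$.

For the third term we add a fourth row. The function $\ell$ is increasing, with $\ell(1)=0$ and $\ell(N^2)=\Theta(\log N)$. Put $\beta(w)=\min\{1,\ell(w)/\ell(N^2)\}$. Give coordinate $i$ the weight $W_i1\{U_i''\le\beta(W_i)\}$, where $(U_i'')$ is a new pairwise independent uniform sequence. These weights are at most $W_i$. So Lemma \ref{lem_weighted} gives $E(\psi(TW)\beta(W))$ within $O(\sqrt k)$. Moreover, since $\psi\le2D$,
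\begin{align}\notag
\left|E\big(\psi(TW)\ell(W)\big)-\ell(N^2)E\big(\psi(TW)\beta(W)\big)\right|\le2D\int_{N^2}^\infty w^{|\Delta|-2}\log w\,dw=O(1).
\end{align}
The third term is therefore also estimated within $O(\Fo\log N/\sqrt k)$. With suitable constants, the total failure probability is at most $0.1$.

The implementation in Appendix \ref{proof_thm_upper} applies at order $1$, since only real parts are used. It needs two additions.

First, it suffices to compute $\beta$ within $1/k$. This changes $E(\psi(TW)\beta(W))$ by at most $E\psi(TW)/k=O(1)$. Now $\beta=(e^{ay}-1)/(e^a-1)$, where $a=2\Delta\log N\in[-2,2]$ is fixed and $y=\log W^*/\log N^2\in[0,1]$. The derivatives of each fixed order in $y$ are uniformly bounded, so one more table evaluates $\beta$ in constant time.

Second, the integral in (\ref{eqn_G}) over $[0,t_0]$ is $O(\Fo\log N/N)$ and can be dropped. On $[t_0,T]$, the factor $r(t)$ multiplies the Monte Carlo error bound by $O(\log N)$, which is allowed.

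\paragraph{The lower bound.} If $\lambda$ is bounded by a constant, Theorem \ref{thm_lower} applies. Otherwise let $M=\lfloor e^{\lambda/100}\rfloor$. Then $M\le N^{0.01}$ and $|\Delta|\log M\le0.01$. We keep the notation of Appendix \ref{proof_thm_lower}.

Alice inserts $M2^le(u_l)$ in block $l$. Bob deletes the blocks above $j$ and \emph{subtracts} $M2^je(v)$ from block $j$. He then inserts $Md$ new coordinates, each equal to $2^j$. After dividing the vector by $M2^j$, we have
\begin{align}\notag
f_\alpha:=\frac{\Fa}d=2q+a_\alpha+M^\Delta,\qquad\quad f_1:=\frac{\Fo}d=2q+a_1+1.
\end{align}
Both quantities are $\Theta(1)$, and $H_\alpha=\log d+(\log f_\alpha-\alpha\log f_1)/\Delta$. Thus
\begin{align}\notag
\frac{\partial H_\alpha}{\partial q}=\frac2{f_1}-\frac2{f_1f_\alpha}\cdot\frac{f_\alpha-f_1}\Delta.
\end{align}
Since $(a_\alpha-a_1)/\Delta\ge0$, we have
\begin{align}\notag
\frac{f_\alpha-f_1}\Delta\ge\frac{M^\Delta-1}\Delta\ge\frac12\log M.
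\end{align}
For $\lambda$ above a suitable constant, $H_\alpha$ therefore decreases in $q$ at rate $\Omega(\lambda)$ on all of $[0,1]$. The case $\alpha=1$ again follows by continuity.

Bob thus learns $q$ within $\theta=C\nu/\lambda\le\theta_0$. The corresponding $d$ is $\Theta(\lambda^2\nu^{-2}\log(1/\delta))=O(N^{0.9}\log^2N)$. The dimension $2dL+Md$ and the mass, which is at most $2^{L+3}Md$, are both at most $N$. Lemma \ref{lem_comm} gives the bound $\Omega(Ld)=\Omega(\lambda^2\nu^{-2}\log(1/\delta)\log N)$. $\Box$

\end{document}
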